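\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=24mm]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cH}{\mathcal H}
\newcommand{\cG}{\mathcal G}
\newcommand{\cU}{\mathcal U}
\newcommand{\cR}{\mathcal R}
\newcommand{\fb}{\mathfrak b}
\newcommand{\sm}{\mathsf m}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Cov}{Cov}
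\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\begin{center}
\large\bf On the maximum of the characteristic polynomial of $\beta$-ensembles
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{0.5cm}
\begin{center}
\begin{minipage}{0.8\textwidth}\footnotesize
Consider the centered logarithm of the characteristic polynomial of a one-cut $\beta$-ensemble with $N$ particles. For every $\beta>0$, we prove that the maxima of its real and imaginary parts over a bulk interval are tight around $\sqrt{2/\beta}\,(\log N-\frac34\log\log N)$. This establishes the Fyodorov--Hiary--Keating prediction up to tightness for these models, including the GOE and the GUE. The proof shows that a macroscopic block of unfolded gaps is contiguous to its counterpart in the circular $\beta$-ensemble, and that blocks of $o(N)$ gaps agree asymptotically in total variation. In the appendix, the result on the real part is extended to real Wigner matrices whose entries take at least three values.
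\end{minipage}
\end{center}

\section{Introduction and main result}

\subsection{Background}
Let $\beta>0$, and let $\lambda_1<\dots<\lambda_N$ have joint density proportional to
\begin{equation}\label{eq:beta}
\prod_{i<j}|\lambda_i-\lambda_j|^\beta\exp\Big(-\frac{\beta N}{2}\sum_{i}V(\lambda_i)\Big).
\end{equation}
We impose the standard one-cut assumptions (A1)--(A4) of \cite{BLZ}, which we summarize as follows.
\begin{enumerate}
\item $V$ is real analytic and satisfies the growth condition (A2) there.
\item The equilibrium measure is supported on one interval $[e_-,e_+]$. Its density is $\sqrt{(x-e_-)(e_+-x)}$ times an analytic function that is positive on this interval.
\item If $F$ is the distribution function of the equilibrium measure, then $\frac12V(x)-\int\log|x-t|\,\dd F(t)$ attains its minimum exactly on $[e_-,e_+]$.
\end{enumerate}
The choice $V(x)=x^2/2$ gives the GOE for $\beta=1$ and the GUE for $\beta=2$. Write $F_N$ for the empirical distribution function, and set
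\begin{equation}\label{eq:fields}
X^0(E):=\sum_j\log|E-\lambda_j|-N\int\log|E-t|\,\dd F(t),\qquad X^\pm(E):=\pm\pi N\big(F(E)-F_N(E)\big).
\end{equation}
Thus $X^0$ and $X^+$ are the real and imaginary parts of the centered log characteristic polynomial. Both fields are asymptotically log-correlated. Fyodorov, Hiary and Keating \cite{FHK} for the CUE, and Fyodorov and Simm \cite{FS} for the GUE, predicted the size and the limiting law of the maximum. For general $\beta$, the expected size is
\[
\sm_N:=\sqrt{\frac2\beta}\Big(\log N-\frac34\log\log N\Big),
\]
with fluctuations of order one.

Much is known for the circular $\beta$-ensemble (C$\beta$E). It consists of the points $\lambda_j=e^{\ii\theta_j}$, $0\le\theta_1<\dots<\theta_N<2\pi$, with density proportional to $\prod_{i<j}|\lambda_i-\lambda_j|^\beta$. For $\beta=2$, the two terms of $\sm_N$ were confirmed in \cite{ABB} and \cite{PZ18}. Chhaibi, Madaule and Najnudel \cite{CMN} then proved tightness for all $\beta$, and Paquette and Zeitouni \cite{PZ25} proved convergence in law. These two works rest on a representation by independent Verblunsky coefficients.

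The results on the real line are less precise. For unitarily invariant ensembles, the leading order was found in \cite{LP} for the real part and in \cite{CFLW} for the imaginary part. Bourgade, Lopatto and Zeitouni \cite{BLZ} obtained the leading order for all the ensembles \eqref{eq:beta} and for Wigner matrices. Augeri and Zeitouni \cite{AZ} reached the $\log\log N$ term of the real part for random Jacobi matrices, and hence for quadratic $V$. Tightness is part of Problem 1 in \cite{BLZ}. For the Gaussian ensembles it is singled out as open in Remark 1.7 of that paper, and it is the hypothesis of Corollary 1.5 there. As far as we know, it has not been proved for any $V$ or any $\beta$. We prove it here for all of them.

\subsection{Comparison with the circular ensemble and main result}

\begin{thm}\label{thm:main}
Let $\beta>0$, let $V$ be as above, and let $I\subset(e_-,e_+)$ be a compact interval of positive length. For each $\star\in\{0,+,-\}$, the sequence
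\[
\sup_{E\in I}X^\star(E)-\sm_N,\qquad N\ge3,
\]
is tight.
\end{thm}

\begin{rem}
In particular, the bulk Kolmogorov--Smirnov statistic $\sup_I|F_N-F|$ equals $(\sm_N+Z_N)/(\pi N)$ with $Z_N$ tight. We do not prove that the centered maxima converge in law.
\end{rem}

Together with \cite{BLZ} and a four moment comparison, the theorem gives the following.

\begin{cor}\label{cor:wigner}
Let $H$ be a real symmetric $N\times N$ matrix with independent entries up to symmetry. Suppose that $\sqrt NH_{ij}\sim\xi$ for $i<j$ and $\sqrt NH_{ii}\sim\xi'$. Here $\xi,\xi'$ are fixed centered variables with stretched exponential tails, $\E\xi^2=1$, $\E\xi'^2>0$, and the support of $\xi$ has at least three points. Define $X^0$ using the semicircle law on $[-2,2]$, and take $\beta=1$. Then $\sup_{|E|<e}X^0(E)-\sm_N$ is tight for every $e\in(0,2)$.
\end{cor}

We derive Theorem \ref{thm:main} from \cite{CMN} by comparing the two point processes. On the circle, put $F(e^{\ii\theta})=\theta/2\pi$. In both ensembles, define the unfolded particles, their displacements and their gap vectors by
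\[
x_j:=NF(\lambda_j),\qquad h_j:=x_j-j,\qquad \mathbf g_{n,L}:=(x_{n+i+1}-x_{n+i})_{-L\le i<L}.
\]
Fix $\fb\in(0,1/2)$, and call $n$ a \emph{bulk index} if $\fb N\le n\le(1-\fb)N$.

\begin{thm}\label{thm:comp}
There is $\delta=\delta(\beta,V,\fb)>0$ with the following property. Let $n,n'$ be bulk indices and let $1\le L\le\delta N/3$, all depending on $N$. Then the law of $\mathbf g_{n,L}$ under \eqref{eq:beta} and the law of $\mathbf g_{n',L}$ under the C$\beta$E are mutually contiguous: a sequence of events has probability tending to zero under one if and only if it does under the other. If $L=o(N)$, the total variation distance between the two laws tends to zero.
\end{thm}

The classical bulk universality theorems \cite{BEY,EY} concern a bounded number of particles. The changes of variables in \cite{Sh,BFG} act on the whole spectrum, but they compare two gases supported on intervals and do not reach the circle. Theorem \ref{thm:comp} allows arbitrary events involving a positive fraction of the particles, which is what the maximum requires.

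Our strategy resembles the treatment of the Cram\'er--von Mises statistic by Bao and He \cite{BH}. Taking the CUE as a model, they smooth the counting function with a Poisson kernel. They keep the low modes, which are smooth linear statistics, and remove the high modes by a covariance estimate that is uniform in $N$. We apply a similar splitting, with their choice of kernel, to a boundary condition. We freeze the particles outside a block of $2K+1$ indices and smooth their displacements with the Poisson kernel of width $\omega K$. The smooth part tilts the conditional law by a linear statistic, at a bounded cost in entropy. The rough part has covariance $O(\omega^c)$ with \emph{every} bounded function of the middle half of the block. We let $\omega\to0$ after $K\to\infty$.

To prove the covariance estimate, we interpolate between boundary conditions and use the Helffer--Sj\"ostrand representation \cite{HS,NS}. For log-gases this framework is due to Erd\H{o}s and Yau \cite{EY}. Energy estimates for the Helffer--Sj\"ostrand equation were used by Armstrong and Wu \cite{AW} for gradient fields and by Boursier \cite{Bo} for Riesz gases. What we add is a weighted energy estimate without logarithmic losses. It controls total variation directly, and it needs no level repulsion, so it holds for all $\beta>0$.

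\subsection{Organization}
Section \ref{s:prelim} collects the known inputs. In Section \ref{s:main} we deduce both theorems from Propositions \ref{pro:local} and \ref{pro:bdry}. These are proved in Sections \ref{s:local} and \ref{s:bdry}, respectively. Section \ref{s:disc} describes what remains open, and Appendix \ref{s:wigner} proves Corollary \ref{cor:wigner}.

\subsection{Conventions}
The constants $c,C>0$ may depend on $\beta,V,\fb$, unless they are called absolute. The letter $a\in(0,1/2]$ denotes a small absolute constant, chosen in Lemma \ref{lem:weighted}. We fix a smooth even function $\chi:\R\to[0,1]$ that equals $1$ on $[-1/2,1/2]$ and vanishes outside $[-1,1]$. We set
\[
\Lambda(t):=\chi(t)\log|t|,\qquad r_0:=\fb N/10,\qquad \cU:=[\fb N/2,(1-\fb/2)N].
\]
The words ``both ensembles'' refer to \eqref{eq:beta} and the C$\beta$E. Products of vectors are taken componentwise, and a dot denotes the scalar product.

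\section{Preliminaries}\label{s:prelim}

\subsection{Estimates for the two ensembles}
On the circle, $X^0$ is defined by \eqref{eq:fields}, and we set $X^\pm:=\pm\pi(N(F-F_N)-h_*)$, where $h_*$ is the average of $N(F-F_N)$ over the circle. Away from the particles, $X^\pm(e^{\ii\theta})=\mp\sum_j\mathrm{Im}\log(1-e^{\ii(\theta_j-\theta)})$. On the line we put $h_*:=0$.

\begin{thm}[\cite{CMN}]\label{thm:cmn}
For the C$\beta$E with any $\beta>0$, and for $\star\in\{0,+,-\}$, the sequence $\sup_{|\lambda|=1}X^\star(\lambda)-\sm_N$ is tight.
\end{thm}

Write $\Fl(\varphi):=\sum_j\varphi(\lambda_j)-N\int\varphi\,\dd F$. A function of the unfolded variable $u\in[0,N]$ is regarded as a function of $\lambda$ through $u=NF(\lambda)$.

\begin{lem}\label{lem:inputs}
The following hold for both ensembles.
\begin{enumerate}
\item[(i)] The event $\mathcal B:=\{\max_{j\in\cU}|h_j|\le N^{a/20}\}$ has probability tending to one.
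\item[(ii)] Let $\varphi(u)$ be continuous and supported in a subinterval of $\cU$ of length $m\ge\sqrt N$. If $\varphi''$ is a measure of total variation at most $1/m$, then $\E|\Fl(\varphi)|\le C$.
\item[(iii)] Let $\Xi(u,\lambda)$, $u\in\cU$, be a smooth function of $(u/N,\lambda)$. Suppose that it and each of its derivatives in these variables are bounded uniformly in $N$, locally in $\lambda$. Then $\sup_{u\in\cU}|\Fl(\Xi(u,\cdot))|$ is tight.
\end{enumerate}
\end{lem}

\begin{proof}
Consider first the line. Part (i) follows from the bulk rigidity estimate of \cite{BEY}; see also \cite{BMP}. The optimal local law of \cite{BMP} gives
\[
\E\big|\Fl\big((\,\cdot-E-\ii t)^{-1}\big)\big|\le C/t
\]
for $E$ in a compact subset of $(e_-,e_+)$ and $0<t\le c$. In the variable $\lambda$, the function in (ii) satisfies $\int|\varphi^{(l)}|\le C(m/N)^{1-l}$ for $l=0,1,2$. Represent it as an integral of resolvents, using the almost analytic extension $(\varphi(E)+\ii t\varphi'(E))\chi(Nt/(cm))$. This gives
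\[
\E|\Fl(\varphi)|\le C\sum_{l=0}^2(m/N)^{l-1}\int|\varphi^{(l)}|\le C.
\]
For each fixed $\varphi\in C_c^\infty(\R)$, the Laplace transform of $\Fl(\varphi)$ converges \cite{BLS}. The uniform boundedness principle therefore gives an integer $l$ with
\begin{equation}\label{eq:macro}
\E|\Fl(\varphi)|\le C\|\varphi\|_{C^l}
\end{equation}
for smooth $\varphi$ supported in $[e_--2,e_++2]$. All particles lie in $[e_--1,e_++1]$ with probability tending to one \cite{BG}. Thus (iii) follows from \eqref{eq:macro} and the inequality $\sup_\cU|\Delta|\le C\int_\cU(|\Delta|/N+|\Delta'|)$.

On the circle, $\max_j|h_j|$ is at most the oscillation of $N(F-F_N)$. So (i) follows from Theorem \ref{thm:cmn}. The power sums $p_k=\sum_j\lambda_j^k$ are orthogonal by rotation invariance. They satisfy $\E|p_k|^2\le C|k|$ for $1\le|k|\le N/2$ by \cite[Theorem 1]{JM}, and always $|p_k|\le N$. This gives \eqref{eq:macro}, and hence (iii). In (ii), the Fourier coefficients of $\varphi$ are at most $C\min(m/N,N/(mk^2))$. Therefore $\E|\Fl(\varphi)|^2\le C+CN/m^2\le C$.
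\end{proof}

We record two consequences. First, let $J=(j_0,j_0+m]$ be a block of $m\ge\sqrt N$ indices within distance $4r_0$ of a bulk index. Put
\[
h_J:=\frac1m\sum_{j\in J}h_j,\qquad R_J(u):=\min\big(1,(u-j_0)_+/m\big).
\]
On $\mathcal B$ we have $\sum_j(R_J(x_j)-R_J(j))=h_J+O(N^{a/10}/m)$. Hence
\begin{equation}\label{eq:ramp}
h_J=\Fl(R_J)+O(1)\qquad\text{on }\mathcal B.
\end{equation}

Second, let $G$ be the inverse of $\lambda\mapsto NF(\lambda)$. For $r\le r_0$ and $u\in\cU$, define
\[
\Xi_r(u,\lambda):=\log|G(u)-\lambda|-\Lambda\Big(\frac{u-NF(\lambda)}r\Big),\qquad \Delta_r(u):=\Fl(\Xi_r(u,\cdot)).
\]
Then
\begin{equation}\label{eq:split}
X^0(G(u))=\sum_j\Lambda\Big(\frac{u-x_j}{r}\Big)-r\int\Lambda+\Delta_r(u).
\end{equation}
The two logarithmic singularities in $\Xi_r$ cancel. If $r/N$ is bounded below, Lemma \ref{lem:inputs}(iii) shows that
\begin{equation}\label{eq:Delta}
\sup_{\cU}\big(|\Delta_r|+N|\Delta_r'|\big)\quad\text{is tight}.
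\end{equation}

\subsection{Log-concave measures}
Write $\Ent(\nu|\mu)$ for relative entropy, and set $\mathcal D(\nu,\mu):=\Ent(\nu|\mu)+\Ent(\mu|\nu)$. We use Pinsker's inequality and the bound
\begin{equation}\label{eq:ent}
\nu(\Omega)\log\frac1{\mu(\Omega)}\le\Ent(\nu|\mu)+\log2.
\end{equation}
A probability measure $e^{-\cH}\dd z$ on an open convex set is called $\alpha$-convex if $\nabla^2\cH\ge\alpha$. Such a measure satisfies the Poincar\'e, logarithmic Sobolev, Talagrand and Gaussian concentration inequalities with constant $O(1/\alpha)$; see \cite{BGL}.

\begin{lem}\label{lem:tilt}
Let $\mu$ and $\nu\propto e^{\cR}\mu$ both be $c/K$-convex. Suppose that $\|\nabla^2\cR\|\le\gamma/K$ everywhere and that $\nu(|\nabla\cR|\le\gamma/\sqrt K)\ge1/2$. Then $\mathcal D(\nu,\mu)\le C(\gamma^2+\gamma^4)$.
\end{lem}

\begin{proof}
The function $|\nabla\cR|$ is $\gamma/K$-Lipschitz, so its variance under $\nu$ is at most $C\gamma^2/K$. Hence $\E_\nu|\nabla\cR|^2\le C\gamma^2/K$. The logarithmic Sobolev inequality for $\mu$ gives $\Ent(\nu|\mu)\le C\gamma^2$. Talagrand's inequality then gives $W_2(\nu,\mu)^2\le CK\gamma^2$. It follows that $\E_\mu|\nabla\cR|^2\le C(\gamma^2+\gamma^4)/K$. Now apply the logarithmic Sobolev inequality for $\nu$.
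\end{proof}

Next let $\mu=e^{-\cH}\dd z$ be a probability measure on a whole Euclidean space, with $\cH$ smooth and uniformly convex and $\nabla^2\cH$ bounded. For vector fields with components in $H^1(\mu)$, put
\[
\cE(v,\psi):=\E\Big[\sum_i\nabla v_i\cdot\nabla\psi_i+v\cdot(\nabla^2\cH)\psi\Big],\qquad \cE(\psi):=\cE(\psi,\psi).
\]

\begin{lem}[Helffer--Sj\"ostrand representation]\label{lem:HS}
Let $\Phi$ be smooth with bounded gradient. There is a field $v\in H^1(\mu)$ such that, for all fields $\psi\in H^1(\mu)$ and all smooth bounded $\phi$ with bounded gradient,
\begin{equation}\label{eq:HS}
\cE(v,\psi)=\E[\nabla\Phi\cdot\psi],\qquad \Cov(\phi,\Phi)=\E[\nabla\phi\cdot v].
\end{equation}
Moreover,
\begin{equation}\label{eq:div}
|\E[\nabla\phi\cdot\psi]|\le\|\phi\|_\infty\,\cE(\psi)^{1/2}.
\end{equation}
\end{lem}

\begin{proof}
For \eqref{eq:HS}, one solves $(-\Delta+\nabla\cH\cdot\nabla)\Psi=\Phi-\E\Phi$ and takes $v=\nabla\Psi$; see \cite{HS,NS}. For smooth compactly supported $\psi$, put $Y=\nabla\cH\cdot\psi-\operatorname{div}\psi$. Integration by parts gives $\E[\nabla\phi\cdot\psi]=\E[\phi Y]$ and
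\[
\E Y^2=\E\Big[\sum_{i,i'}\partial_i\psi_{i'}\,\partial_{i'}\psi_i+\psi\cdot(\nabla^2\cH)\psi\Big]\le\cE(\psi).
\]
Such fields are dense in $H^1(\mu)$, so \eqref{eq:div} follows.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:comp}}\label{s:main}

Let $K$ be a large integer and put $M:=K^{a/10}$. For $|t|\le3K/2$, let
\[
U(t):=-\sum_{j>2K}\log(1-t^2/j^2).
\]
This is the potential of unit charges at the integers $|j|>2K$. Extend $U$ smoothly to $\R$ so that $c/K\le U''\le C/K$.

A \emph{boundary datum} is a pair $(y,f)$, where $y=(y_j)_{K<|j|\le2K}$ is increasing and $f:\R\to\R$ is smooth. It defines a probability measure
\[
\mu_{y,f}(\dd z)\propto\prod_{i<i'}(z_{i'}-z_i)^\beta\prod_{i,j}|z_i-y_j|^\beta\prod_i e^{-\beta(U+f)(z_i)}\,\dd z
\]
on the simplex $y_{-K-1}<z_{-K}<\dots<z_K<y_{K+1}$. We write $\mu_K$ for the measure of the lattice datum $y_j=j$, $f=0$. Set
\begin{equation}\label{eq:S}
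S_m^\pm:=\sum_{j=K+1}^{K+m}(y_{\pm j}\mp j),\qquad [y]:=\sum_\pm\bigg(\frac{|S_K^\pm|}K+\sum_{m=1}^K\Big(\frac mK\Big)^{a/2}\frac{|S_m^\pm|}{m^2}\bigg).
\end{equation}

\begin{defn}
For $A\ge1$, the datum $(y,f)$ is \emph{$A$-good} if
\[
\max_j|y_j-j|\le M,\qquad [y]\le A,\qquad \|f'\|_\infty\le A/K,\qquad \|f''\|_\infty\le AM/K^2.
\]
\end{defn}

The $A$-good data form a convex set containing the lattice datum. Their measures are $c/K$-convex once $K$ is large in terms of $A$.

Let $\mathcal F_{n,K}$ be the $\sigma$-algebra generated by the $\lambda_j$ with $|j-n|>K$. The two theorems rest on the following propositions, whose proofs are postponed.

\begin{pro}\label{pro:local}
There is $\delta\in(0,\fb/100)$ such that, for every $\varepsilon>0$, there is $A$ with the following property. Consider either ensemble with $N$ large, a bulk index $n$, and $N/\log N\le K\le\delta N$. There are an event $\cG\in\mathcal F_{n,K}$ with $\P(\cG)\ge1-\varepsilon$ and $\mathcal F_{n,K}$-measurable $\mathfrak s,y,f$ such that, on $\cG$, the datum $(y,f)$ is $A$-good and
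\[
\mathcal D(\nu,\mu_{y,f})\le A(K/N)^2.
\]
Here $\nu$ is the conditional law of $(x_{n+i}-\mathfrak s)_{|i|\le K}$ given $\mathcal F_{n,K}$.
\end{pro}

\begin{pro}\label{pro:bdry}
Fix $A\ge1$ and $\omega\in(0,10^{-3})$. The following hold as $K\to\infty$, uniformly over $A$-good data $(y^0,f^0)$ and $(y^1,f^1)$.
\begin{enumerate}
\item[(i)] There is $\tilde f$ such that $(y^0,\tilde f)$ is $CA\omega^{-3}$-good, and the laws of $(z_i)_{|i|\le K/2}$ under $\mu_{y^0,\tilde f}$ and $\mu_{y^1,f^1}$ are within $CA\omega^{a/2}+o(1)$ in total variation.
\item[(ii)] For $L\le\omega K$, the laws of $(z_{i+1}-z_i)_{-L\le i<L}$ under $\mu_{y^0,f^0}$ and $\mu_{y^1,f^1}$ are within $CA|\log\omega|^{-1/2}+o(1)$ in total variation.
\end{enumerate}
\end{pro}

Call an event \emph{inner} if it depends only on the gaps between the particles $z_i$, $|i|\le K/2$. Given $n$, we also view it as an event for the ensemble by setting $z_i=x_{n+i}$. The shift $\mathfrak s$ does not affect such events.

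\begin{lem}\label{lem:cond}
For every $\varepsilon\in(0,1)$ there is $p>0$ such that, in the setting of Proposition \ref{pro:local}, the following holds on $\cG$ for every inner event $\Omega$. If one of $\P(\Omega|\mathcal F_{n,K})$ and $\mu_K(\Omega)$ is at least $\varepsilon$, then the other is at least $p$. In particular, $\P$ and $\mu_K$ are mutually contiguous on inner events.
\end{lem}

\begin{proof}
Take two $A$-good data and suppose that $\mu_{y^1,f^1}(\Omega)\ge\varepsilon'$. For small $\omega=\omega(A,\varepsilon')$, Proposition \ref{pro:bdry}(i) gives $\mu_{y^0,\tilde f}(\Omega)\ge\varepsilon'/2$. Lemma \ref{lem:tilt}, with $\cR=\beta\sum_i(f^0-\tilde f)(z_i)$, bounds $\mathcal D(\mu_{y^0,\tilde f},\mu_{y^0,f^0})$ in terms of $A$ and $\omega$. By \eqref{eq:ent}, $\mu_{y^0,f^0}(\Omega)$ is bounded below by a positive number depending only on $A$ and $\varepsilon'$.

Apply this to $(y,f)$ and the lattice datum, in either order. By Proposition \ref{pro:local} and \eqref{eq:ent}, lower bounds also pass between $\nu$ and $\mu_{y,f}$ in both directions. This proves the first claim. For the second, note that $\mu_K(\Omega)\ge\varepsilon$ implies $\P(\Omega)\ge(1-\varepsilon)p$, and that $\P(\Omega)>2\varepsilon$ implies $\mu_K(\Omega)\ge p$.
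\end{proof}

It will be important that $p$ does not depend on the ratio $K/N$.

\begin{proof}[Proof of Theorem \ref{thm:comp}]
For contiguity, apply Lemma \ref{lem:cond} to both ensembles with $K=\lfloor\delta N\rfloor$. If $L=o(N)$, choose $K\ge N/\log N$ with $L=o(K)$ and $K=o(N)$. Combine Proposition \ref{pro:local}, Pinsker's inequality and Proposition \ref{pro:bdry}(ii). In either ensemble, the law of the gap vector is within $\varepsilon+CA|\log\omega|^{-1/2}+o(1)$ of its law under $\mu_K$. Let $N\to\infty$, then $\omega\to0$, and then $\varepsilon\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose $\fb$ such that $F(I)\subset(2\fb,1-2\fb)$.

\emph{Step 1: the maximum as a function of the gaps.} For an integer $r$ and the block $J=[n-r,n+r]$, define
\[
T^0_r(n):=\sup_{x_{n-r}\le u\le x_{n+r}}\ \sum_{|j-n|\le3r}\Lambda\Big(\frac{u-x_j}r\Big)-r\int\Lambda,\qquad T_r^\pm(n):=\pi\max_{j\in J}\big(\pm(h_j-h_J)\big).
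\]
Each is a fixed function $T_r^\star$ of $\mathbf g_{n,3r}$. We take $K=6r$ throughout, so that $T_r^\star$ defines inner events.

Suppose that $n$ is a bulk index, $K\le\delta N$, and $r/N$ is bounded below. We claim that, in both ensembles,
\begin{equation}\label{eq:loc}
T_r^\star(n)-\sup_{x_{n-r}\le u\le x_{n+r}}X^\star(G(u))\quad\text{is tight}.
\end{equation}
For $\star=0$, the terms with $|j-n|>3r$ in \eqref{eq:split} vanish on $\mathcal B$, so the claim follows from \eqref{eq:Delta}. For $\star=\pm$, the difference in \eqref{eq:loc} is at most $\pi|h_J-h_*|+\pi$ in absolute value. We estimate $h_J$ by \eqref{eq:ramp}. Write $R_J$ as a smooth step $\tilde R$ on the same interval plus a bounded multiple of a function covered by Lemma \ref{lem:inputs}(ii). On the line, $\Fl(\tilde R)$ is tight by Lemma \ref{lem:inputs}(iii). On the circle, $h_*=\Fl(u/N)$, and the same statement applies to the smooth periodic function $\tilde R(u)-u/N$. This proves \eqref{eq:loc}.

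\emph{Step 2: bounds for $\mu_K$.} Given $r$, consider the C$\beta$E with $N=\lceil K/\delta\rceil$ and $n=\lfloor N/2\rfloor$. Then $\sm_N-\sm_r$ is bounded. By Theorem \ref{thm:cmn} and \eqref{eq:loc}, $(T_r^\star(n)-\sm_r)_+$ is tight.

The circle is covered by a bounded number of arcs of length $2\pi r/N$. By Theorem \ref{thm:cmn}, rotation invariance and a union bound, the supremum of $X^\star$ on any one such arc exceeds $\sm_N-C$ with probability at least $c$. On $\mathcal B$, the range in \eqref{eq:loc} contains a deterministic arc of this length. Hence $\P(T_r^\star(n)\ge\sm_r-C_*)\ge c/2$ for some $C_*$ and all large $r$.

Lemma \ref{lem:cond} transfers both facts to $\mu_{6r}$. Thus there is $p_*>0$ such that
\begin{equation}\label{eq:ref}
(T_r^\star-\sm_r)_+\text{ is tight under }\mu_{6r},\qquad \mu_{6r}(T_r^\star\ge\sm_r-C_*)\ge p_*\quad\text{for all large }r.
\end{equation}

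\emph{Step 3: the upper bound.} Return to \eqref{eq:beta} and take $r=\lfloor\delta N/6\rfloor$. On $\mathcal B$, a bounded number of intervals $[\lambda_{n-r},\lambda_{n+r}]$, with deterministic bulk indices $n$, cover $I$. By \eqref{eq:ref}, Lemma \ref{lem:cond} and \eqref{eq:loc}, $(\sup_IX^\star-\sm_N)_+$ is tight.

\emph{Step 4: the lower bound.} Fix $\varepsilon<p_*$, let $p$ be given by Lemma \ref{lem:cond}, and fix an integer $l_0\ge1/(\varepsilon p)$. Take $r=\lfloor\delta'N\rfloor$ with $\delta'\le\delta/6$ small. We can then choose $l_0$ disjoint blocks $[n_l-K,n_l+K]$ whose particles all lie in $I$ on $\mathcal B$. Let $\cG_l$ be the corresponding events from Proposition \ref{pro:local}, and put
\[
\Omega_l:=\{T_r^\star(n_l)\ge\sm_r-C_*\},\qquad \mathcal N_l:=\bigcap_{l'\ne l}\Omega_{l'}^c,\qquad \mathcal N:=\bigcap_{l}\Omega_l^c.
\]
Since $\mathcal N_l\in\mathcal F_{n_l,K}$, Lemma \ref{lem:cond} and \eqref{eq:ref} give
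\[
\P(\Omega_l\cap\mathcal N_l)\ge p\,\P(\mathcal N_l\cap\cG_l)\ge p\,(\P(\mathcal N)-\varepsilon).
\]
The events $\Omega_l\cap\mathcal N_l$ are disjoint. Summing over $l$ gives $\P(\mathcal N)\le\varepsilon+1/(l_0p)\le2\varepsilon$.

Now apply \eqref{eq:loc} to the $l_0$ blocks, and note that $\sm_N-\sm_r$ is bounded in terms of $\delta'$. We obtain $C_\varepsilon$ such that $\P(\sup_IX^\star<\sm_N-C_\varepsilon)\le3\varepsilon$ for all large $N$.
\end{proof}

\section{Proof of Proposition \ref{pro:local}}\label{s:local}

Put
\[
\mathfrak s:=n+h_{(n+K,n+2K]},\qquad z_i:=x_{n+i}-\mathfrak s\quad(|i|\le K),\qquad y_j:=x_{n+j}-\mathfrak s\quad(|j|>K).
\]
The vector $y$ of the datum consists of the $y_j$ with $|j|\le2K$. We work on the event
\begin{equation}\label{eq:ext}
|y_j-j|\le M\quad\text{for }K<|j|\le3r_0,\qquad |\mathfrak s-n|\le M.
\end{equation}
It belongs to $\mathcal F_{n,K}$, and it contains $\mathcal B$ for large $N$.

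\emph{Step 1: the partial sums.} Define $S_m^\pm$ by \eqref{eq:S} for all $m\le2r_0$. Let $J,J'$ be blocks as in \eqref{eq:ramp}, with lengths comparable to each other and to the diameter of $J\cup J'$. Lemma \ref{lem:inputs}(ii) applies to a constant multiple of $R_J-R_{J'}$. Hence $\E[\mathbf 1_{\mathcal B}|h_J-h_{J'}|]\le C$.

Now $S_m^\pm/m$ is the difference between the averages of $h$ over a block of length $m$ and over $(n+K,n+2K]$. We join these blocks by a chain of such pairs, doubling or halving the length at each step. For $S_m^-$, we add one step from $[n-2K,n-K)$ to $(n+K,n+2K]$. This gives
\[
\E\big[\mathbf 1_{\mathcal B}|S_m^\pm|\big]\le Cm\big(1+|\log(m/K)|\big),\qquad \sqrt N\le m\le2r_0.
\]
The terms $m<\sqrt N$ contribute at most $CM(\sqrt N/K)^{a/2}=o(1)$ to $[y]$. Therefore
\begin{equation}\label{eq:Z}
Z:=[y]+K\sum_\pm\sum_{K\le m\le2r_0}\frac{|S_m^\pm|}{m^3}\qquad\text{satisfies}\qquad\E[\mathbf 1_{\mathcal B}Z]\le C.
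\end{equation}

\emph{Step 2: the distant particles.} Let $\kappa(t):=\frac{\dd}{\dd t}\Lambda(t/r_0)$. This function is odd, equals $1/t$ for $|t|\le r_0/2$, and vanishes for $|t|\ge r_0$. It satisfies $|\kappa^{(l)}(t)|\le C|t|^{-1-l}$ for $l\le2$. For $|t|\le3K/2$, define $f$ up to a constant by
\begin{equation}\label{eq:f}
U'(t)+f'(t)=-\sum_{|j|>2K}\kappa(t-y_j).
\end{equation}
By \eqref{eq:ext} and the ordering of the particles, only $|j|\le2r_0$ contribute. With $\tilde\kappa(t):=\kappa(t)-1/t$, we have
\[
f'(t)=\sum_{2K<|j|\le2r_0}\big(\kappa(t-j)-\kappa(t-y_j)\big)-\lim_{T\to\infty}\sum_{|j|\le T}\tilde\kappa(t-j).
\]
The function $\tilde\kappa$ is smooth and odd. The total variations of $\tilde\kappa$ and $\tilde\kappa'$ are $O(1/N)$ and $O(1/N^2)$. Comparison with integrals shows that the last term is $O(1/N)$ and that its derivative is $O(1/N^2)$.

The first sum has derivative $O(M/K^2)$, and it equals
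\[
\sum_{2K<|j|\le2r_0}\kappa'(t-j)(y_j-j)+O(M^2/K^2).
\]
Summation by parts bounds this by $C(Z+1)/K$. Multiply $f'$ by a cutoff on the scale $K$ that equals $1$ on $[-5K/4,5K/4]$ and is supported in $(-3K/2,3K/2)$. This extends $f$ to $\R$ without changing $\mu_{y,f}$. The resulting datum $(y,f)$ is $C(Z+1)$-good.

\emph{Step 3: the smooth part of the interaction.} Let $\varrho$ be the density of $\nu$. It lives on the same simplex as $\mu_{y,f}$. On the line, $V/2$ equals $\int\log|\cdot-t|\,\dd F(t)$ up to a constant on $[e_-,e_+]$. On the circle, this integral is zero. We split the logarithm as in the definition of $\Xi_{r_0}$ and include the Jacobian of the unfolding. This gives
\[
\beta^{-1}\partial_i\log\varrho=\sum_{j\ne n+i}\kappa(x_{n+i}-x_j)+\zeta_i,
\]
where
\[
\zeta_i:=\Delta_{r_0}'(x_{n+i})-\partial_u\Xi_{r_0}(x_{n+i},\lambda_{n+i})+\beta^{-1}(\log|G'|)'(x_{n+i}).
\]
For $|j-n|\le2K$ we have $|x_{n+i}-x_j|\le4K\le r_0/2$, so $\kappa(t)=1/t$ in these terms. Comparing with \eqref{eq:f}, we find that $\nu\propto e^{\cR}\mu_{y,f}$ with $\nabla\cR=\beta\zeta$.

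On the whole simplex, $|\partial_i\zeta_i|\le C/N$ and $|\partial_{i'}\zeta_i|\le C/N^2$ for $i'\ne i$. Hence $\|\nabla^2\cR\|\le C/N$. We choose $\delta$ so small that this is at most half the convexity constant $c/K$ of $\mu_{y,f}$. This choice does not depend on $\varepsilon$.

By \eqref{eq:Delta} and Markov's inequality, there is $A'=A'(\varepsilon)\ge1$ such that the condition
\begin{equation}\label{eq:median}
\nu\big(\max_i|\zeta_i|\le A'/N\big)\ge1/2
\end{equation}
fails with probability at most $\varepsilon/3$. Let $\cG$ be the event that \eqref{eq:ext}, \eqref{eq:median} and $Z\le A'$ all hold. By \eqref{eq:Z}, $\P(\cG)\ge1-\varepsilon$ if $A'$ and $N$ are large. On $\cG$, Lemma \ref{lem:tilt} applies with $\gamma=CA'K/N$. This proves the proposition. \qed

\section{Proof of Proposition \ref{pro:bdry}}\label{s:bdry}

\subsection{The interpolation}
In this subsection and the next, $(y^0,f^0)$ and $(y^1,f^1)$ are any two data that are good with a fixed constant, and $K$ is large in terms of that constant. Let $(y^\tau,f^\tau)$, $0\le\tau\le1$, be their linear interpolation, and put $b:=y^1-y^0$.

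We first remove the singularity of the logarithm. For $0<\eta\le1$, define $g$ on $\R$ by
\[
g(1)=0,\qquad g'(t)=-\int_t^\infty\frac{\dd u}{u^2+\eta^2}.
\]
As $\eta\to0$, $g(t)$ tends to $-\log t$ for $t>0$ and to $+\infty$ for $t<0$, locally uniformly. Also $g(t)\ge-|t-1|$. Let $\P_\tau\propto e^{-\cH_\tau}\dd z$ on $\R^{2K+1}$, where
\[
\beta^{-1}\cH_\tau:=\sum_{i<i'}g(z_{i'}-z_i)+\sum_{i,j}g\big(\sgn(j)(y_j^\tau-z_i)\big)+\sum_i(U+f^\tau)(z_i).
\]
By dominated convergence, $\P_\tau\to\mu_{y^\tau,f^\tau}$ in total variation as $\eta\to0$. The same argument applies along convergent sequences of $\tau$, so the convergence is uniform in $\tau$. We fix $\eta$ so that this distance is at most $e^{-K}$ for all $\tau$. No estimate below depends on $\eta$.

The Hessian has the form
\[
\psi\cdot(\nabla^2\cH_\tau)\psi=\sum_{i<i'}B_{ii'}(\psi_i-\psi_{i'})^2+\sum_ik_i\psi_i^2,\qquad B_{ii'}:=\frac{\beta}{(z_i-z_{i'})^2+\eta^2}.
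\]
Here $k_i=k(z_i)$. Similarly, $-\partial_i\partial_\tau\cH_\tau=s_i=s(z_i)$. The two functions are
\begin{align*}
k(t)&:=\sum_j\frac\beta{(t-y_j^\tau)^2+\eta^2}+\beta(U+f^\tau)''(t),\\
s(t)&:=\sum_j\frac{\beta b_j}{(t-y_j^\tau)^2+\eta^2}-\beta(f^1-f^0)'(t).
\end{align*}
Apply Lemma \ref{lem:HS} to $\Phi=-\partial_\tau\cH_\tau$. We obtain a field $v$ such that
\begin{equation}\label{eq:v}
\cE(v,\psi)=\E_\tau[s\cdot\psi],\qquad \frac{\dd}{\dd\tau}\E_\tau\phi=\E_\tau[\nabla\phi\cdot v].
\end{equation}
Set $\cS_t:=\{\max_i|z_i-i|\le tK^{3/4}\}$.

\begin{lem}\label{lem:apriori}
We have $\max_i|v_i|\le3M$ almost everywhere, and $\P_\tau(\cS_{1/4}^c)\le e^{-cK}$.
\end{lem}

\begin{proof}
Since $|b_j|\le2M$ and $(U+f^\tau)''\ge c/K$, we have $|s|\le3Mk$. Take $\psi_i=(v_i-3M)_+$ in \eqref{eq:v}. The gradient terms and the terms containing $B_{ii'}$ are nonnegative. Hence $\E_\tau\sum_ik_i\psi_i^2\le0$, that is, $v_i\le3M$. The same argument applies to $-v$.

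For the second claim, consider first $\mu_K$. Its Hamiltonian $\cH$ is minimized at $z^*_i=i$, because the forces in the integer lattice cancel. Its density vanishes on the boundary of the simplex, so integration by parts gives $\E[(z-z^*)\cdot\nabla\cH]=2K+1$. By convexity, $\E|z-z^*|^2\le CK^2$. Gaussian concentration then gives $|z-z^*|\le CK$ outside an event of probability $e^{-cK}$.

If $z_i-i=t\ge4$, then $i+t<K+1$, and $z_{i'}-i'\ge t/2$ for $i\le i'\le i+t/2$. Thus $t^3\le C|z-z^*|^2$. Negative deviations are treated symmetrically. Therefore
\[
\mu_K\big(\max_i|z_i-i|>CK^{2/3}\big)\le e^{-cK}.
\]

Now interpolate from the lattice datum to an arbitrary good datum. Let $\varphi$ be a smooth nondecreasing step function. By \eqref{eq:v} and the first claim, $\E_\tau\varphi(\pm(z_i-i)-3M\tau)$ is nonincreasing in $\tau$. A union bound over $i$ and the signs shows that $\cS_{1/4}^c$ has probability at most $e^{-cK}$ under the measure of every good datum. This applies in particular to $(y^\tau,f^\tau)$, and hence to $\P_\tau$.
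\end{proof}

Consequently, a quantity bounded by $K^C$ and supported outside $\cS_{1/4}$ has expectation $o(1)$. We use this without further comment.

Fix a smooth cutoff $0\le\Theta_0\le1$ that equals $1$ on $\cS_{1/4}$, is supported in $\cS_{1/2}$, and satisfies $|\nabla\Theta_0|\le K$. Let $\phi$ be smooth with $|\phi|\le1$. Suppose that a field $\psi\in H^1(\P_\tau)$ is bounded by $K^C$ and satisfies $\nabla\phi\cdot\psi=\nabla\phi\cdot v$ on $\cS_{1/2}$. Then
\[
\nabla(\Theta_0\phi)\cdot(v-\psi)=\phi\,\nabla\Theta_0\cdot(v-\psi).
\]
By \eqref{eq:v} and \eqref{eq:div}, uniformly in $\phi$ and $\tau$,
\begin{equation}\label{eq:key}
\Big|\frac{\dd}{\dd\tau}\E_\tau[\Theta_0\phi]\Big|\le\cE(\psi)^{1/2}+o(1).
\end{equation}
No derivative of $\phi$ appears on the right. It remains to find such fields $\psi$ with small energy.

\subsection{The weighted estimate}
For bounded Lipschitz functions $\xi_i(z)$ and a field $u\in H^1(\P_\tau)$, expanding the squares gives
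\begin{equation}\label{eq:comm}
\cE(\xi u)=\cE(u,\xi^2u)+\E_\tau\Big[\sum_i|\nabla\xi_i|^2u_i^2+\sum_{i<i'}B_{ii'}(\xi_i-\xi_{i'})^2u_iu_{i'}\Big].
\end{equation}
Our weights depend on the positions of the particles. The factor $(\xi_i-\xi_{i'})^2$ then cancels the singularity of $B_{ii'}$. Define
\[
d(t):=\max\big(K^{3/4},\min(K-|t|,K/4)\big),\qquad \tilde w:=(d/K)^a,\qquad w:=\tilde w-K^{-a/4},
\]
and write $d_i,\tilde w_i,w_i$ for the values at $z_i$. The function $w$ vanishes for $|t|\ge K-K^{3/4}$. It equals the constant $w(0)\ge1/3$ for $|t|\le3K/4$.

We use two elementary facts, both with absolute constants. First, summing over the nearer half of $y$ gives
\begin{equation}\label{eq:hardy}
k(t)\ge c\beta/d(t)\qquad\text{whenever }w(t)\ne0.
\end{equation}
Second, on $\cS_1$ we have $\#\{i:d_i\le t\}\le C\min(t,K)$ for all $t>0$. Hence, for nonincreasing $\varphi\ge0$,
\begin{equation}\label{eq:count}
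\sum_i\varphi(d_i)\le C\int_0^K\varphi(t)\,\dd t\qquad\text{on }\cS_1.
\end{equation}

\begin{lem}\label{lem:weighted}
If the absolute constant $a$ is small enough, then
\[
\cE(wv)+\frac1K\E_\tau|v|^2\le C\,\E_\tau\Big[\mathbf 1_{\cS_1}\sum_iw_i^2d_is_i^2\Big]+o(1).
\]
\end{lem}

\begin{proof}
Put $t=|\log(d_i/d_{i'})|$. Since $a\le1/2$, we have $\sinh(at/2)\le2a\sinh(t/4)$. Therefore
\[
(w_i-w_{i'})^2=4\tilde w_i\tilde w_{i'}\sinh^2(at/2)\le4a^2\tilde w_i\tilde w_{i'}\frac{(\sqrt{d_i}-\sqrt{d_{i'}})^2}{\sqrt{d_id_{i'}}}.
\]
As $|z_i-z_{i'}|\ge|d_i-d_{i'}|$, it follows that
\[
B_{ii'}(w_i-w_{i'})^2|v_iv_{i'}|\le2\beta a^2\,\frac{\tilde w_i^2v_i^2+\tilde w_{i'}^2v_{i'}^2}{\sqrt{d_id_{i'}}\,(d_i+d_{i'})}.
\]
By \eqref{eq:count}, $\sum_{i'}d_{i'}^{-1/2}(d_i+d_{i'})^{-1}\le Cd_i^{-1/2}$ on $\cS_1$. Also $(w')^2\le a^2\tilde w^2/d^2\le\beta a^2\tilde w^2/d$ for large $K$. Thus \eqref{eq:comm} and \eqref{eq:v} give
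\begin{equation}\label{eq:w1}
\cE(wv)\le\E_\tau\sum_iw_i^2v_is_i+C\beta a^2Y+o(1),\qquad Y:=\E_\tau\sum_i\frac{\tilde w_i^2v_i^2}{d_i}.
\end{equation}

Next, $\tilde w^2\le2w^2+2K^{-a/2}$, and $\sum_i1/d_i\le C\log K$ on $\cS_1$. By \eqref{eq:hardy} and Lemma \ref{lem:apriori},
\begin{equation}\label{eq:w2}
Y\le\frac C\beta\,\E_\tau\sum_ik_iw_i^2v_i^2+CK^{-a/2}M^2\log K+o(1)\le\frac C\beta\,\cE(wv)+o(1).
\end{equation}
The constants $C$ in \eqref{eq:w1} and \eqref{eq:w2} are absolute and do not depend on $a$. We fix $a$ so that the second term in \eqref{eq:w1} is at most $\frac14\cE(wv)+o(1)$.

By \eqref{eq:hardy}, the first term in \eqref{eq:w1} is at most $\frac14\cE(wv)+C\,\E_\tau\sum_iw_i^2d_is_i^2$. On the support of $w$ we have $|s|\le K$, so the indicator of $\cS_1$ may be inserted. This proves the bound on $\cE(wv)$. Finally, $\tilde w^2/d\ge1/K$, so $K^{-1}\E_\tau|v|^2\le Y$, and \eqref{eq:w2} completes the proof.
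\end{proof}

\subsection{Poisson smoothing and the proof of (i)}
Now let both data be $A$-good. For $\ell\in(0,\infty]$, put
\[
P_\ell(t):=\sum_j\frac{b_j}{(t-j)^2+\ell^2}.
\]
For finite $\ell$, this is $\pi/\ell$ times the convolution of $\sum_jb_j\delta_j$ with the Poisson kernel of width $\ell$. By convention $P_\infty=0$.

\begin{lem}\label{lem:source}
If $w(t)\ne0$ and $d=d(t)$, then
\[
\bigg|\sum_j\frac{b_j}{(t-y_j^\tau)^2+\eta^2}-P_\ell(t)\bigg|\le\frac{CA}d\Big(\frac Kd\Big)^{a/2}\min\Big(1,\frac{\ell^2}{d^2}\Big)+\frac{CM^2}{d^2}.
\]
\end{lem}

\begin{proof}
Replacing $(t-y_j^\tau)^2+\eta^2$ by $(t-j)^2$ costs at most $CM^2/d^2$. What remains is $\sum_jb_jq(|t-j|)$, where $q(u):=u^{-2}-(u^2+\ell^2)^{-1}$. The function $u^2q(u)$ is nonincreasing, and $0\le-q'(u)\le4q(u)/u$.

Consider the indices $j>K$. Put $D=K-t\in[d,2K]$ and $\Sigma_m=b_{K+1}+\dots+b_{K+m}$. Summation by parts gives
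\[
\Big|\sum_{m=1}^Kb_{K+m}\,q(D+m)\Big|\le D^2q(D)\bigg(\frac{|\Sigma_K|}{K^2}+4\sum_{m=1}^K\frac{|\Sigma_m|}{(D+m)^3}\bigg).
\]
Use $(D+m)^{-3}\le m^{-2+a/2}D^{-1-a/2}$ and $[y^0],[y^1]\le A$. The right side is then at most $CA(K/D)^{a/2}Dq(D)$. This expression decreases in $D$, so we may replace $D$ by $d$. The indices $j<-K$ are symmetric.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:bdry}(i)]
Take $\ell=\omega K$, and define $\tilde f$ by $\tilde f'=(f^1)'-P_\ell$. For $m\le K$ we have $|S_m^\pm|\le K^2(m/K)^{a/2}|S_m^\pm|/m^2$. Hence $\sum_{m\le K}|S_m^\pm|\le AK^2$ and $|S_K^\pm|\le AK$ for both data. The Poisson kernel $(u^2+\ell^2)^{-1}$ is bounded by $\ell^{-2}$, and its derivative is bounded by $\ell^{-3}$. Summation by parts therefore gives $|P_\ell|\le CA\omega^{-3}/K$. Directly, $|P_\ell'|\le CM/\ell^2$. So $(y^0,\tilde f)$ is $CA\omega^{-3}$-good.

Interpolate between $(y^0,\tilde f)$ and $(y^1,f^1)$. Then $s/\beta$ is exactly the difference estimated in Lemma \ref{lem:source}. By Lemma \ref{lem:weighted} and \eqref{eq:count},
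\[
\cE(wv)\le CA^2\int_0^K\Big(\frac tK\Big)^a\min\Big(1,\frac{\ell^4}{t^4}\Big)\frac{\dd t}t+o(1)\le CA^2\omega^a+o(1).
\]
Here the term $M^2/d^2$ contributes at most $CM^4K\cdot K^{-9/4}=o(1)$.

If $\phi$ depends only on $(z_i)_{|i|\le K/2}$, then \eqref{eq:key} applies with $\psi=wv/w(0)$. Integrate over $\tau$ and take the supremum over smooth $\phi$ with $|\phi|\le1$.
\end{proof}

\subsection{Smaller blocks and the proof of (ii)}
This subsection is needed only for the total variation statement in Theorem \ref{thm:comp}.

\begin{proof}[Proof of Proposition \ref{pro:bdry}(ii)]
Interpolate directly between the two data, and put $\hat v:=wv/w(0)$. Use Lemma \ref{lem:source} with $\ell=\infty$, the bound $|(f^1-f^0)'|\le2A/K$, and Lemma \ref{lem:weighted}. These give
\begin{equation}\label{eq:energy}
\cE(\hat v)+K^{-1}\E_\tau|v|^2\le CA^2.
\end{equation}
For each power of two $R\in[4\omega K,\sqrt\omega K]$, set
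\[
e_R:=\E_\tau\sum_{R<i'\le2R}\Big(|\nabla\hat v_{i'}|^2+\sum_iB_{ii'}(\hat v_i-\hat v_{i'})^2\Big).
\]
Since $\sum_Re_R\le2\cE(\hat v)$, we can choose $R$ with $e_R\le CA^2/|\log\omega|$. Let $0\le\Theta\le1$ be a $K$-Lipschitz cutoff that equals $1$ on $\cS_{1/2}$ and is supported in $\cS_1$. Define
\[
\bar v:=\frac1R\sum_{R<i'\le2R}\hat v_{i'},\qquad u_i:=v_i-\bar v,\qquad \xi_i:=\Theta\,\chi(z_i/R).
\]
If $\phi$ is a function of the gaps between $z_{-L},\dots,z_L$, then $\sum_i\partial_i\phi=0$. Moreover, $\xi_i=1$ on $\cS_{1/2}$ for $|i|\le L$. Hence \eqref{eq:key} applies with $\psi=\xi u$.

To bound $\cE(\xi u)$, introduce
\[
Q:=\E_\tau\Big[\mathbf 1_{\cS_1}\sum_i\frac{R\,u_i^2}{(R+|i|)^2}\Big].
\]
On $\cS_1$, we have $B_{ii'}\ge c(R+|i|)^{-2}$ for $R<i'\le2R$. We also have $|v_i-\hat v_i|\le|v_i|\mathbf 1(|i|>K/2)$ there. Jensen's inequality and \eqref{eq:energy} give
\begin{equation}\label{eq:Q}
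Q\le Ce_R+CRK^{-2}\E_\tau|v|^2\le Ce_R+CA^2\sqrt\omega.
\end{equation}
Furthermore, $\sum_{i'}B_{ii'}(\xi_i-\xi_{i'})^2\le CR(R+|i|)^{-2}$ on $\cS_1$. So both terms of the last expectation in \eqref{eq:comm} are at most $CQ+o(1)$.

By \eqref{eq:v}, the remaining term in \eqref{eq:comm} is
\begin{equation}\label{eq:last}
\cE(u,\xi^2u)=\E_\tau\sum_i\xi_i^2u_i(s_i-k_i\bar v)-\E_\tau\sum_i\nabla\bar v\cdot\nabla(\xi_i^2u_i).
\end{equation}
At most $CR$ of the $\xi_i$ are nonzero. For these indices, $|i|\le2R$, $|s_i|\le CA/K$ and $k_i\le C/K$. Also $\E_\tau\bar v^2\le CA^2K/R$ by \eqref{eq:energy}. Hence the first term of \eqref{eq:last} is at most $CQ+CA^2R/K$.

For the second term, use
\[
\nabla(\xi_i^2u_i)=\xi_i\nabla(\xi_iu_i)+\xi_iu_i\nabla\xi_i,\qquad \E_\tau\Big[|\nabla\bar v|^2\sum_i\xi_i^2\Big]\le Ce_R.
\]
Its absolute value is then at most $\frac12\cE(\xi u)+Ce_R+CQ+o(1)$. Together with \eqref{eq:Q}, this gives $\cE(\xi u)\le CA^2/|\log\omega|+o(1)$. Integrating \eqref{eq:key} over $\tau$ finishes the proof.
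\end{proof}

\section{Further discussion}\label{s:disc}

We close with three questions that the present argument leaves open.

\vspace{1ex}
\noindent$\bullet$ {\it The limiting law}

Problem 1 of \cite{BLZ} also asks for convergence in law and for the tail of the limit. Contiguity preserves tightness but not laws. Our comparison involves tilts by smooth linear statistics. A natural input for the finer question would therefore be the joint limit, in the C$\beta$E, of the maxima over arcs and the low Fourier modes.

\vspace{1ex}
\noindent$\bullet$ {\it The edges}

The Kolmogorov--Smirnov statistic over the whole line also involves the particles near $e_\pm$. Covering them takes a number of blocks that grows with $N$. One would need a quantitative form of Lemma \ref{lem:cond} that can be summed over these blocks.

\vspace{1ex}
\noindent$\bullet$ {\it Entries with two values}

Corollary \ref{cor:wigner} excludes Bernoulli matrices. A law on two points cannot share four moments with a law that has a Gaussian component, so the argument of the appendix does not apply to it.

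\appendix

\section{Wigner matrices}\label{s:wigner}

We prove Corollary \ref{cor:wigner} by the four moment method \cite{TV}. The maximum is smoothed as in \cite{LLM,BLZ}.

Theorem 1.4 of \cite{BLZ} concerns $H'=\sqrt{1-\varepsilon^2}\,W+\varepsilon W^{\mathrm G}$. Here $\varepsilon\in(0,1)$ is fixed, $W$ is a real Wigner matrix with stretched exponential tails and positive diagonal variance, and $W^{\mathrm G}$ is an independent GOE matrix. The theorem couples $H'$ to a GOE matrix so that the difference of the two values of
\[
Y_e:=\sup_{|E|<e}X^0(E)
\]
is tight. By Theorem \ref{thm:main}, $Y_e-\sm_N$ is therefore tight for $H'$, for every $e\in(0,2)$.

Since $\xi$ takes at least three values, $\E\xi^4>(\E\xi^3)^2+1$. Every pair $(m_3,m_4)$ with $m_4>m_3^2+1$ occurs as the third and fourth moments of a bounded centered variable of variance one \cite{TV}. For small $\varepsilon$, we can thus choose $W$ so that the entries of $H'$ and $H$ share four moments off the diagonal and two on it.

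Extend $X^0$ to the upper half plane by \eqref{eq:fields}, and let $Y_e':=\sup_{|E|<e}X^0(E+\ii/N)$. Moving $E$ to $E+\ii/N$ increases each $\log|E-\lambda_j|$ and changes the centering by $O(1)$. Hence $Y_e\le Y_e'+C$.

Conversely, $X^0(\cdot+\ii/N)$ is the convolution of $X^0|_\R$ with the Poisson kernel of width $1/N$. On the event $\|H\|\le3$, whose probability tends to one, $X^0\le CN$ on $\R$. For $e<e'<2$, the kernel has mass $O(1/N)$ beyond distance $e'-e$. So on this event
\[
Y_e'\le\max(Y_{e'},0)+C_{e,e'}.
\]
The same bounds hold for $H'$. Thus, for either matrix, $Y_e-\sm_N$ is tight for all $e$ if and only if $Y_e'-\sm_N$ is tight for all $e$.

Let $(E_l)$ be a grid of mesh $N^{-2}$ in $(-e,e)$, and put
\[
\Psi(H):=\frac1{\log N}\log\sum_l\exp\big(X^0(E_l+\ii/N)\log N\big)-\sm_N.
\]
The function $X^0(\cdot+\ii/N)$ is $CN^2$-Lipschitz, so $\Psi=Y_e'-\sm_N+O(1)$. The derivatives of $\Psi$ of orders $1$ to $5$ in any one matrix entry are bounded by $C(\log N)^4\Gamma^5$, where
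\[
\Gamma:=1+\max_{l,i,j}\big|\big((H-E_l-\ii/N)^{-1}\big)_{ij}\big|\le1+N.
\]
The local semicircle law and eigenvector delocalization \cite{BK} give $\P(\Gamma>N^{\varepsilon'})\le N^{-D}$ for all fixed $\varepsilon',D>0$ and large $N$. This holds uniformly over the matrices obtained by taking some entries from $H$ and the others from $H'$. By the resolvent identity, the bound persists when one entry ranges over $[-N^{-1/3},N^{-1/3}]$.

Replace the entries one at a time. Expand to fourth order off the diagonal and to second order on it. For every bounded smooth $\varphi$ with bounded derivatives, we get
\[
|\E\varphi(\Psi(H))-\E\varphi(\Psi(H'))|\le C_\varphi N^{6\varepsilon'}\big(N^2\cdot N^{-5/2}+N\cdot N^{-3/2}\big).
\]
The right side tends to zero if $\varepsilon'<1/12$. Since $\Psi(H')$ is tight, so is $\Psi(H)$. This proves the corollary. \qed

\end{document}
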